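\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\n{{\mathfrak n}}
\def\q{{\mathfrak q}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\LL{{\mathcal L}}
\def\CC{{\mathcal C}}
\def\EE{{\mathcal E}}
\def\MM{{\mathcal M}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\map}{map}

\begin{document}

\title{Nilpotent Components of the Variety of Lie Algebras}
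\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct irreducible components of the variety of $n$-dimensional
complex Lie algebras that consist entirely of nilpotent Lie algebras, for
$n=36$, $n=39$ and every $n\geq 42$. The general member of such a component
is not a degeneration of any Lie algebra other than itself. This disproves
a 1993 conjecture of Grunewald and O'Halloran. The number of these
components tends to infinity with $n$. The proof is a calculation, in
degrees $0$ and $-1$, in the complex of derivations of the Sullivan model
of a nilmanifold.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Lie brackets on $\C^n$ form an affine algebraic set $\LL_n$, cut out of
the space of alternating bilinear maps by the Jacobi identity. The group
$\GL_n(\C)$ acts on $\LL_n$ by change of basis, and its orbits are the
isomorphism classes. A Lie algebra $\n$ is a \emph{degeneration} of $\g$ if
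it lies in the Zariski closure of the orbit of $\g$. The degeneration is
\emph{proper} if $\n\not\cong\g$. A Lie algebra is \emph{rigid} if its
orbit is open.

Nilpotent Lie algebras tend to occur as limits of other Lie algebras. For
$n\geq2$, this observation can be made precise in three ways.
\begin{itemize}
\item[(A)] Every nilpotent Lie algebra in $\LL_n$ is a proper degeneration.
\item[(B)] No irreducible component of $\LL_n$ consists of nilpotent Lie
algebras.
\item[(C)] No nilpotent Lie algebra in $\LL_n$ is rigid.
\end{itemize}
Assertion (A) is the conjecture of Grunewald and O'Halloran \cite{G-O}, and
(C) is the older conjecture attributed to Vergne \cite{Ver}. A point that
lies on only one component, and whose orbit has the largest dimension
occurring in that component, is not a proper degeneration. So (A) implies
(B). The closure of an open orbit is a component, so (B) implies (C). The
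aim of this paper is to show that (A) and (B) are false.

The earlier results known to us for Lie algebras all support (A). Grunewald
and O'Halloran deform a Lie algebra by means of a derivation of an ideal of
codimension one. With this construction, Herrera-Granada and Tirao
\cite{HG-T} proved (A) for every nilpotent Lie algebra that has a non-zero
semisimple derivation, and for all nilpotent Lie algebras of dimension $7$.
Filiform algebras of dimensions $8$ and $9$ are treated in
\cite{HG-T2,HG-M-V}. The analogue of (A) for Leibniz algebras fails in
dimension $4$ \cite{I-K-V}, but this does not decide the question for Lie
algebras.

Our approach has a parallel in the homotopy theory of function spaces. In
\cite{L-S}, Lupton and Smith compute the rank of the fundamental group of a
component of $\map(X,Y)$, for nilpotent $X$ and $Y$, from a complex of
derivations of Sullivan models. They decompose $Y$ into principal
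fibrations and follow the derivations through the decomposition, one stage
at a time. When $X=Y$ is a nilmanifold, the decomposition is a central
series of its Lie algebra $\n$. The homology that they need is in degree
$1$. Two degrees lower, the same complex contains the infinitesimal
deformations of $\n$. We construct a three-stage example in which every
homology class of degree $-1$ comes from varying the last $k$-invariant.
Such variations preserve nilpotency, and we obtain

\begin{introtheorem}\label{thm:component}
Let $k$ and $m$ be integers with $m\geq6$ and $2\lfloor k/2\rfloor\geq m+4$,
and put $n=3k+m$. Let $\q$ be the product of $k$ copies of the
three-dimensional Heisenberg algebra. Then the closure $\CC_{k,m}$ of the
set of central extensions of $\q$ by $\C^m$ is an irreducible component of
$\LL_n$. Every member of $\CC_{k,m}$ is nilpotent of class at most $3$. The
scheme defined by the Jacobi identity is smooth at the general point of
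$\CC_{k,m}$, and
$$\dim\CC_{k,m}=n^2+2(m-1)k^2-2k(m+2)-m^2.$$
\end{introtheorem}

The same calculation determines the dimension of the general orbit in this
component. This gives

\begin{introtheorem}\label{thm:degeneration}
The general member of $\CC_{k,m}$ is not a proper degeneration of any Lie
algebra. In particular, the Grunewald--O'Halloran conjecture is false for
$n=36$, for $n=39$ and for every $n\geq42$. In each of these dimensions
there is a counterexample that is nilpotent of class $3$ and has rational
structure constants.
\end{introtheorem}

\begin{remark}
The components $\CC_{k,m}$ have moduli, so our examples are not rigid (see
Example~\ref{ex:homology}). We do not settle (C). Nor do we claim that $36$
is the least dimension in which (A) fails.
\end{remark}

\begin{remark}
The description of the tangent space of $\LL_n$ by cocycles goes back to
Nijenhuis and Richardson \cite{N-R}. The strategy of showing that a family
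of nilpotent algebras is a component by matching it with a tangent space is
that of Iarrobino and Emsalem \cite{I-E} for commutative algebras; see also
Jelisiejew \cite{Jel}. Their method is usually applied to graded algebras.
For Lie algebras this is impossible, since a grading produces a
non-nilpotent deformation. We destroy the grading by identifying brackets
of different lengths, a device familiar from the characteristically
nilpotent algebra of Dixmier and Lister \cite{D-L}.
\end{remark}

Among the consequences, we show that $\LL_n$ has at least
$\lfloor(n-35)/12\rfloor$ components consisting of nilpotent Lie algebras,
and that the dimension of such a component can grow like $n^3$. We also
obtain counterexamples over the real numbers.

The paper is arranged as follows. Section~\ref{sec:example} presents the
Lie algebra on which everything rests. Section~\ref{sec:models} describes
its minimal model. In Section~\ref{sec:derivations} we recall the
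derivation complex and give a criterion for a family of central extensions
to be a component. We verify the criterion and prove both theorems in
Section~\ref{sec:proofs}. Section~\ref{sec:consequences} contains the
consequences.

We close with some conventions. Vector spaces are finite-dimensional and
complex unless we say otherwise. Topological terms applied to $\LL_n$ refer
to the Zariski topology, and a property holds for the \emph{general} member
of an irreducible set if it holds on a non-empty open subset. We write
$\Der(\g)$ for the space of derivations of a Lie algebra $\g$. The orbit of
$\g\in\LL_n$ has dimension $n^2-\dim\Der(\g)$, and its boundary is a union
of orbits of smaller dimension \cite[1.8]{Bor}. Thus
\begin{equation}\label{eq:orbit}
\dim\Der(\n)>\dim\Der(\g)\quad\text{if $\n$ is a proper degeneration of $\g$.}
\end{equation}

\section{An Example}\label{sec:example}

Fix $k$ and $m$ as in Theorem~\ref{thm:component}. Form a graph on the
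vertices $1,\dots,k$ with edges $\{1,2\},\{3,4\},\dots$, adding the edge
$\{k-1,k\}$ when $k$ is odd. Write $i\sim j$ if $i$ and $j$ are joined by
an edge. We need three properties of this graph. Every vertex has a
neighbour. For every vertex $j$, the set
$$I_j=\{\,i : i\neq j,\ i\not\sim j\,\}$$
has at least $m+2$ elements. For every vertex $l$, there is an edge with
both ends in $I_l$.

Let $V_i$ have basis $x_i,y_i$, and put $V=V_1\oplus\dots\oplus V_k$. Let
$U$ have basis $u_1,\dots,u_k$, and let $W=\C^m$. Choose vectors
$p_1,q_1,\dots,p_k,q_k,z$ in $W$. Define an alternating bracket on
$$\n=V\oplus U\oplus W$$
by
\begin{equation}\label{eq:bracket}
[x_i,y_i]=u_i,\qquad [x_i,u_i]=p_i,\qquad [y_i,u_i]=q_i,\qquad
[x_i,y_j]=z\ \text{ for } i\sim j,
\end{equation}
all other brackets of basis vectors being zero unless determined by
skew-symmetry. The subspace $W$ is central. The only bracket of basis
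vectors not in $W$ is $\pm[x_i,y_i]$, and $u_i$ commutes with every basis
vector other than $x_i$ and $y_i$. Hence the Jacobi identity holds. The
quotient $\n/W$ is the algebra $\q$ of Theorem~\ref{thm:component}.

Define $w_i\colon V_i\to W$ by $w_i(v)=[v,u_i]$, and let $W_i$ be its
image, the span of $p_i$ and $q_i$. We impose the following conditions.
\begin{itemize}
\item[(G1)] The sum of any three of the $W_i$ has dimension $6$, and any
$k-1$ of the $W_i$ span $W$.
\item[(G2)] $z\notin W_i+W_j$ for all $i$ and $j$.
\item[(G3)] For each $j$, if $T\in\End(W)$ satisfies $T(W_i)\subseteq
W_i+W_j$ for all $i\in I_j$, then $(T-s)(W)\subseteq W_j$ for some scalar
$s$.
\end{itemize}

\begin{lemma}\label{lem:general}
Conditions \textup{(G1)--(G3)} hold for a general choice of the vectors
$p_i,q_i,z$. In particular, they hold for some choice of vectors in $\Q^m$.
\end{lemma}

\begin{proof}
The parameter space $W^{2k+1}$ is irreducible and its rational points are
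dense. So it suffices to show that each condition, for each choice of
indices, holds on a non-empty open set. For (G1) and (G2) this is clear,
since $m\geq6$ and $k-1\geq m$.

Fix $j$, and work in the open set where $\dim(W_i+W_j)=4$ for all $i\in
I_j$. There, the maps $T$ in (G3) are the solutions of the linear equations
$$T(w)\wedge p_i\wedge q_i\wedge p_j\wedge q_j=0\qquad(i\in I_j,\
w\in\{p_i,q_i\}),$$
whose coefficients are polynomials in the parameters. The solution space
contains $\C\cdot1\oplus\Hom(W,W_j)$, of dimension $2m+1$, and (G3) asserts
equality. This is an open condition. It remains to satisfy it at one point
of our open set; that point need not satisfy (G1).

Multiply vectors in $W=\C^m$ coordinatewise. Put $a=(1,2,\dots,m)$, and let
$W_j$ be the span $P$ of $a$ and $a^2$. Let $e_1,\dots,e_m$ be the standard
basis, and set $e_{m+1}=(1,\dots,1)$ and $e_{m+2}=a^3$. Read these
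subscripts modulo $m+2$.

Any three consecutive vectors $e_{r-1},e_r,e_{r+1}$ are independent modulo
$P$. Indeed, a relation expresses a combination of the standard basis
vectors among the three as $f(a)$, for a polynomial $f$. If all three are
standard basis vectors, then $f$ has degree at most $2$ and at least
$m-3\geq3$ roots. Otherwise $f$ has degree at most $3$ and at least
$m-2\geq4$ roots. In both cases $f=0$, and the relation is trivial.

Take $m+2$ of the planes $W_i$, $i\in I_j$, to be the planes $\langle
e_r,e_{r+1}\rangle$. Take the others to be any planes meeting $P$
trivially. If $T$ is as in (G3), then
$$T(e_r)\in\big(\langle e_{r-1},e_r\rangle+P\big)\cap
\big(\langle e_r,e_{r+1}\rangle+P\big)=\langle e_r\rangle+P.$$
Write $T(e_r)\equiv t_re_r$ modulo $P$. After subtracting a scalar from
$T$, we may assume $t_{m+1}=0$. With $t=(t_1,\dots,t_m)$, we have
$T(w)\equiv tw$ for all $w\in W$. Taking $w=e_{m+1}$ gives $t\in P$, say
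$t=\alpha a+\beta a^2$. Taking $w=e_{m+2}$ gives
$$-t_{m+2}\,a^3+\alpha a^4+\beta a^5\in P.$$
The vectors $a,a^2,\dots,a^5$ are independent, so $\alpha=\beta=0$. Thus
$t=0$ and $T(W)\subseteq P$.
\end{proof}

From now on, $\n$ denotes the Lie algebra \eqref{eq:bracket} for a choice
of vectors satisfying (G1)--(G3). The smallest case is $k=10$, $m=6$, of
dimension $36$.

For $a\in\n$, write $a_V$ and $a_U$ for its components in $V$ and $U$, and
$a_j$ for its component in $V_j$. We will use the following facts, all
immediate from \eqref{eq:bracket} and (G1).
\begin{itemize}
\item[(F1)] For $v'\in V_j$ we have $[a,v']_U=[a_j,v']\in\C u_j$. This
vanishes for all $v'\in V_j$ only if $a_j=0$.
\item[(F2)] For $v'\in V_j$ we have
$\big[\sum_l\gamma_lu_l,\,v'\big]=-\gamma_j\,w_j(v')$, and $w_j$ is
injective.
\item[(F3)] If $i\sim j$ and $0\neq v\in V_i$, then $[v,v']=z$ for some
$v'\in V_j$.
\end{itemize}
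It follows that the centre of $\n$ is $W$, that $[\n,\n]=U\oplus W$, and
that $\n$ has class exactly $3$.

To see the purpose of the vector $z$, let $E$ act on $V$, $U$ and $W$ by
$1$, $2$ and $3$ respectively. Let $\alpha$ be a non-zero linear form on
$\n$ that vanishes on $U\oplus W$, and put
$$[a,b]_t=[a,b]+t\big(\alpha(a)Eb-\alpha(b)Ea\big).$$
If $z$ were zero, then $E$ would be a derivation, and $[\ ,\ ]_t$ would be
a non-nilpotent Lie bracket for every $t\neq0$. This is the construction of
\cite{G-O}. With our choice of $z$, the Jacobi identity fails to first
order. For $i\sim j$, both in $I_l$, the error on the triple $(x_i,y_j,v)$
with $v\in V_l$ is $(2-3)\,t\,\alpha(v)z$. We will see that this error
cannot be repaired, and that there is no other way to leave the nilpotent
locus.

\section{Minimal Models of Nilpotent Lie Algebras}\label{sec:models}

The Chevalley--Eilenberg algebra $\MM_\g=(\Lambda\g^*,d)$ of a nilpotent
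Lie algebra $\g$ is a minimal Sullivan algebra generated in degree $1$. If
$\g$ has rational structure constants, the corresponding simply connected
real Lie group has a lattice, and the rational form of $\MM_\g$ is the
minimal model of the compact quotient \cite{Nom}. A central extension of
Lie algebras corresponds to a principal torus bundle, and its extension
class is the $k$-invariant of the bundle.

For our example the tower of principal bundles corresponds to
$$\n\longrightarrow\q\longrightarrow V,$$
where $V$ is regarded as an abelian Lie algebra. The first $k$-invariant is
given by $du_i^*=-x_i^*y_i^*$. The second is a class in $H^2(\q;W)$. Its
terms involving $p_i$ and $q_i$ lie in $V^*\otimes U^*\otimes W$, and those
involving $z$ lie in $\Lambda^2V^*\otimes W$. We record two dimensions for
later use.

\begin{lemma}\label{lem:q}
We have $\dim Z^2(\q;\C)=2k^2+k$ and $\dim\Der(\q)=2k^2+4k$.
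\end{lemma}

\begin{proof}
Write a $2$-form on $\q$ as
$$\theta+\sum_i\alpha_iu_i^*+\sum_{i<j}c_{ij}u_i^*u_j^*,\qquad
\theta\in\Lambda^2V^*,\quad\alpha_i\in V^*.$$
It is closed if and only if all the $c_{ij}$ vanish and
$\sum_i\alpha_ix_i^*y_i^*=0$. The last equation says that $\alpha_i\in
V_i^*$ for each $i$. So the closed forms have dimension $k(2k-1)+2k$.

A derivation of $\q$ is determined by its restriction $V\to V\oplus U$. By
(F1), the relations $[V_i,V_j]=0$ of $\q$, for $i\neq j$, force the
component $V\to V$ to preserve each $V_i$. Conversely, any linear map with
this property extends to a derivation. This gives $4k+2k\cdot k$.
\end{proof}

\section{Derivations and Components of the Variety of Lie Algebras}
\label{sec:derivations}

Let $\psi\colon A\to B$ be a map of differential graded algebras. As in
\cite{L-S}, let $\Der_r(A,B;\psi)$ be the space of derivations along $\psi$
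that lower degree by $r$, with differential $\theta\mapsto
d_B\theta-(-1)^r\theta d_A$. We allow $r$ to be negative. The main theorem
of \cite{L-S} states that, for a map $f\colon X\to Y$ of connected
nilpotent CW complexes of finite type with $X$ finite, the rank of
$\pi_1(\map(X,Y;f))$ is the dimension of $H_1(\Der(\MM_Y,\MM_X;\MM_f))$.

Now let $f\colon\g\to\g'$ be a homomorphism of nilpotent Lie algebras. A
derivation of $\MM_{\g'}$ is determined by its values on the generators, so
$$\Der_r(\MM_{\g'},\MM_\g;\MM_f)\cong
\Hom(\Lambda^{1-r}\g,\g')=C^{1-r}(\g;\g').$$
Up to sign, the differential is that of Lie algebra cohomology. When $f$ is
the identity, the homology in degrees $1$, $0$ and $-1$ is the centre of
$\g$, the space of outer derivations, and $H^2(\g;\g)$. Explicitly, the
space $B^2(\g;\g)$ of boundaries in degree $-1$ consists of the maps
$$\partial\varphi(a,b)=[\varphi a,b]+[a,\varphi b]-\varphi[a,b],\qquad
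\varphi\in\End(\g).$$
The space $Z^2(\g;\g)$ of cycles consists of the alternating maps $c$ that
satisfy
\begin{equation}\label{eq:cocycle}
\sum_{\mathrm{cyc}}\Big(\big[c(a,b),e\big]+c\big([a,b],e\big)\Big)=0
\end{equation}
for all $a,b,e\in\g$, the sum being over cyclic permutations of $(a,b,e)$.
Equation \eqref{eq:cocycle} is the linearized Jacobi identity. So
$Z^2(\g;\g)$ is the Zariski tangent space at $\g$ of the scheme defined by
the Jacobi identity, and $B^2(\g;\g)$ is the tangent space of the orbit
\cite{N-R}.

Let $Z$ be the centre of $\g$ and put $\bar\g=\g/Z$. For this principal
stage, the exact sequence of derivation homology in \cite[Sec.~4]{L-S}
continues below degree $1$ as
$$\cdots\to H^2(\g;Z)\to H^2(\g;\g)\to H^2(\g;\bar\g)\to
H^3(\g;Z)\to\cdots,$$
where the last map is induced by the $k$-invariant. Regard a cocycle in
$Z^2(\bar\g;Z)$ as a map $\Lambda^2\g\to\g$ that takes values in $Z$ and
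vanishes when an argument lies in $Z$. These cocycles contribute to the
first term of the sequence, and they are the variations of the
$k$-invariant. The next result describes what happens when they account for
all of the second term.

\begin{proposition}\label{prop:criterion}
Let $\g\in\LL_n$ have centre $Z$ of dimension $m$, and suppose that
\begin{equation}\label{eq:criterion}
Z^2(\g;\g)=Z^2(\bar\g;Z)+B^2(\g;\g).
\end{equation}
Let $\EE\subseteq\LL_n$ be the set of Lie algebras that are central
extensions of $\bar\g$ by $\C^m$. Then the Jacobi scheme is smooth at $\g$,
the set $\EE$ contains an open neighbourhood of $\g$ in $\LL_n$, and the
closure of $\EE$ is the only irreducible component through $\g$. Its
dimension is
$$n^2+m\dim Z^2(\bar\g;\C)-\dim\Der(\bar\g)-mn.$$
\end{proposition}

\begin{proof}
Let $\mu$ be the bracket of $\g$. For $c\in Z^2(\bar\g;Z)$, the map $\mu+c$
is the bracket of a central extension of $\bar\g$ by $Z$, and every such
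extension is isomorphic to one of these. So $\EE$ is the image of the
morphism
$$\Phi\colon\GL_n(\C)\times Z^2(\bar\g;Z)\to\LL_n,\qquad
\Phi(g,c)=g\cdot(\mu+c).$$
The source of $\Phi$ is smooth and irreducible. Hence $\overline{\EE}$ is
irreducible, and its dimension is at least the rank of $d\Phi$ at any
point. At $(1,0)$ the image of $d\Phi$ is the right-hand side of
\eqref{eq:criterion}. Therefore
$$\dim Z^2(\g;\g)\leq\dim\overline{\EE}\leq\dim_\mu\LL_n\leq\dim Z^2(\g;\g).$$
All these numbers are equal, so the Jacobi scheme is smooth at $\mu$, and
$\overline{\EE}$ is the unique component through $\mu$. Since $d\Phi$ is
surjective at $(1,0)$, the morphism $\Phi$ is smooth, and hence open, on a
neighbourhood of that point. Thus $\EE$ contains a neighbourhood of $\mu$.

For the dimension, note that $\partial\varphi(a,w)=[a,\varphi w]$ for $w\in
Z$. So $\partial\varphi$ lies in $Z^2(\bar\g;Z)$ if and only if $\varphi$
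preserves $Z$ and induces a derivation of $\bar\g$. Such maps $\varphi$
form a space of dimension $\dim\Der(\bar\g)+mn$. This space contains
$\ker\partial=\Der(\g)$. The two summands in \eqref{eq:criterion} therefore
meet in dimension
$$\dim\Der(\bar\g)+mn-\dim\Der(\g).$$
Since $\dim B^2(\g;\g)=n^2-\dim\Der(\g)$, the formula follows.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

We compute the cycles of degree $0$, and then those of degree $-1$, for the
algebra $\n$ of Section~\ref{sec:example}. In both cases we work through
the stages of the tower $\n\to\q\to V$. The $U$-component of the cycle
condition restricts the values of a cycle in $V$. The $W$-component, which
involves the last $k$-invariant, then disposes of what remains.

Throughout this section, $i,j,l$ are distinct indices, and $v\in V_i$,
$v'\in V_j$, $v''\in V_l$, unless we say otherwise. We regard $\Hom(V,W)$
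as a space of endomorphisms of $\n$ that vanish on $U\oplus W$. These are
derivations. We will also use the fact that, for an endomorphism $A$ of a
plane,
\begin{equation}\label{eq:scalar}
A+\tr A=3\lambda\quad\text{implies}\quad A=\lambda,
\end{equation}
as one sees by taking traces.

\begin{proposition}\label{prop:der}
We have $\Der(\n)=\ad(V)\oplus\Hom(V,W)$. This space has dimension
$2k(m+1)$.
\end{proposition}

\begin{proof}
Let $\delta$ be a derivation. It preserves the centre $W$. Since $[v,v']\in
W$, the equation
\begin{equation}\label{eq:cross}
\delta[v,v']=[\delta v,v']+[v,\delta v']
\end{equation}
and (F1) show that $(\delta v)_j=0$. So $(\delta v)_V=A_iv$ for some
$A_i\in\End(V_i)$. It follows that $\delta u_i\equiv(\tr A_i)u_i$ modulo
$W$, and then that
$$\delta\,w_i(v)=[\delta v,u_i]+[v,\delta u_i]=w_i\big((A_i+\tr A_i)v\big).$$
Thus $\delta$ preserves every $W_i$. Fix $j$. By (G3), there is a scalar
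$3\lambda$ such that $(\delta-3\lambda)(W)\subseteq W_j$. For $i\neq j$ we
get $(\delta-3\lambda)(W_i)\subseteq W_i\cap W_j=0$. These $W_i$ span $W$,
so $\delta=3\lambda$ on $W$. By \eqref{eq:scalar}, $A_i=\lambda$ for every
$i$.

Equation \eqref{eq:cross} now reads
$$\lambda[v,v']=[(\delta v)_U,v']+[v,(\delta v')_U].$$
The terms on the right lie in $W_j$ and $W_i$ respectively. Choosing
$[v,v']=z$ and using (G2), we find $\lambda=0$. Since $W_i\cap W_j=0$, both
terms on the right vanish for all $v$ and $v'$. By (F2), $(\delta
v)_U\in\C u_i$ for $v\in V_i$.

There is therefore $b_i\in V_i$ with $(\delta v)_U=[b_i,v]$ for all $v\in
V_i$. Put $b=\sum_ib_i$. The derivation $\delta-\ad b$ maps $V$ into the
centre, and $V$ generates $\n$, so this derivation lies in $\Hom(V,W)$.
Finally, (F1) shows that $\ad$ is injective on $V$ and that the sum is
direct.
\end{proof}

\begin{proposition}\label{prop:cocycles}
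We have $Z^2(\n;\n)=Z^2(\q;W)+B^2(\n;\n)$.
\end{proposition}

\begin{proof}
Let $c\in Z^2(\n;\n)$. We subtract boundaries from $c$ until it takes
values in $W$ and vanishes whenever an argument lies in $W$. Each map
$\varphi$ below is specified on one of the summands $V$, $U$, $W$ and is
zero on the other two.

\smallskip
\noindent\emph{Step 1: Normalization.}
For $w\in W$, equation \eqref{eq:cocycle} on the triples $(a,b,w)$ says
that $a\mapsto c(a,w)$ is a derivation. By Proposition~\ref{prop:der}, this
derivation is congruent modulo $\Hom(V,W)$ to $a\mapsto[a,\varphi w]$, for
a unique linear map $\varphi\colon W\to V$. Since
$\partial\varphi(a,w)=[a,\varphi w]$, subtracting $\partial\varphi$ gives
\begin{equation}\label{eq:N1}
c(U\oplus W,\,W)=0\qquad\text{and}\qquad c(V,W)\subseteq W.
\end{equation}
For $\varphi\colon U\to\n$, we have $\partial\varphi(\n,W)=0$ and
$\partial\varphi(x_i,y_i)=-\varphi(u_i)$. So, keeping \eqref{eq:N1}, we may
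also arrange that
\begin{equation}\label{eq:N2}
c(x_i,y_i)=0\qquad\text{for all }i.
\end{equation}
For any $b\in V$, define $T_b\in\End(W)$ by $T_b(w)=c(b,w)$.

\smallskip
\noindent\emph{Step 2: The values in $V$.}
On the triple $(v,v',v'')$, equation \eqref{eq:cocycle} is
\begin{equation}\label{eq:three}
\sum_{\mathrm{cyc}}\big[c(v,v'),v''\big]=\sum_{\mathrm{cyc}}T_{v''}[v,v'].
\end{equation}
The right-hand side lies in $W$. By (F1), the coefficient of $u_l$ on the
left shows that $c(v,v')_l=0$. Define $A^i_{v'}\in\End(V_i)$ by
$A^i_{v'}v=c(v',v)_i$. Then
\begin{equation}\label{eq:cV}
c(v',v)_V=A^i_{v'}v-A^j_vv'.
\end{equation}

Write $A=A^i_{v'}$, and apply \eqref{eq:cocycle} to $(v',x_i,y_i)$. Using
\eqref{eq:N1} and \eqref{eq:N2}, and working modulo $W$, we get
$[Ax_i,y_i]+[x_i,Ay_i]+c(u_i,v')\equiv0$. That is,
\begin{equation}\label{eq:cross u}
c(v',u_i)\equiv(\tr A)\,u_i\pmod W.
\end{equation}

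Next apply \eqref{eq:cocycle} to $(v',v,u_i)$. We have $[u_i,v']=0$, and
$c([v',v],u_i)=0$ by \eqref{eq:N1}. Three of the remaining four terms are
\begin{gather*}
\big[c(v',v),u_i\big]=w_i(Av),\qquad
\big[c(u_i,v'),v\big]=(\tr A)\,w_i(v),\\
c\big([v,u_i],v'\big)=-T_{v'}w_i(v).
\end{gather*}
Therefore
$$T_{v'}w_i(v)=w_i\big((A+\tr A)v\big)+\big[c(v,u_i),v'\big].$$
In particular the last bracket lies in $W$, so $c(v,u_i)_j=0$ by (F1). This
holds for every $j\neq i$, and we may write
$$c(v,u_i)\equiv G_iv+\sum_{r=1}^k\gamma_{ir}(v)\,u_r\pmod W,$$
with $G_i\in\End(V_i)$ and $\gamma_{ir}\in V_i^*$. By (F2), we arrive at
\begin{equation}\label{eq:T}
T_{v'}w_i(v)=w_i\big((A^i_{v'}+\tr A^i_{v'})v\big)+[G_iv,v']
-\gamma_{ij}(v)\,w_j(v').
\end{equation}

\smallskip
\noindent\emph{Step 3: The action on the centre.}
For $i\in I_j$ we have $[G_iv,v']=0$, so \eqref{eq:T} gives
$T_{v'}(W_i)\subseteq W_i+W_j$. By (G3),
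$$T_{v'}=3\lambda(v')+S_{v'},\qquad S_{v'}(W)\subseteq W_j.$$
This decomposition is unique, so $\lambda$ is linear on each $V_j$. We
extend it linearly to $V$.

Now take $j\sim i$. Equation \eqref{eq:T} shows that $[G_iv,v']\in W_i+W_j$
for all $v'\in V_j$. By (F3) and (G2), $G_i=0$. This holds for every $i$.
For arbitrary $i\neq j$, we can therefore compare the components of
\eqref{eq:T} in $W_i$ and $W_j$. Using \eqref{eq:scalar}, we obtain
\begin{equation}\label{eq:AS}
A^i_{v'}=\lambda(v')\qquad\text{and}\qquad
S_{v'}w_i(v)=-\gamma_{ij}(v)\,w_j(v').
\end{equation}

The second equation says that, for $w\in W_i$, the map $v'\mapsto S_{v'}w$
is a scalar multiple of $w_j$. Since the $W_i$ with $i\neq j$ span $W$,
there is a linear form $\beta_j$ on $W$ with
$$S_{v'}w=\beta_j(w)\,w_j(v')\qquad(w\in W,\ v'\in V_j).$$
Define $\varphi\colon W\to U$ by $\varphi(w)=\sum_j\beta_j(w)u_j$. Then
$\partial\varphi(v',w)=S_{v'}w$, while $\partial\varphi$ vanishes on
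$(U\oplus W)\times W$ and on each $(x_i,y_i)$. So $c-\partial\varphi$ still
satisfies \eqref{eq:N1} and \eqref{eq:N2}, and all the formulas above apply
to it. We replace $c$ by $c-\partial\varphi$. Now $S_{v'}=0$, and
\eqref{eq:AS} gives
\begin{equation}\label{eq:after}
T_{v'}=3\lambda(v'),\qquad A^i_{v'}=\lambda(v'),\qquad
\gamma_{ij}=0\quad(i\neq j).
\end{equation}

\smallskip
\noindent\emph{Step 4: The form $\lambda$ vanishes.}
By \eqref{eq:cV} and \eqref{eq:after}, we have
$c(v,v')_V=\lambda(v)v'-\lambda(v')v$. These components contribute
$2\sum_{\mathrm{cyc}}\lambda(v'')[v,v']$ to the left-hand side of
\eqref{eq:three}. The right-hand side is
$3\sum_{\mathrm{cyc}}\lambda(v'')[v,v']$. Hence
\begin{equation}\label{eq:three again}
\sum_{\mathrm{cyc}}\big[c(v,v')_U,v''\big]=
\sum_{\mathrm{cyc}}\lambda(v'')[v,v'].
\end{equation}
Given $l$, choose $i\sim j$ with both in $I_l$, and take $v=x_i$ and
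$v'=y_j$. Let $\kappa$ be the coefficient of $u_l$ in $c(x_i,y_j)$. By
(F2), equation \eqref{eq:three again} gives
$$-\kappa\,w_l(v'')\equiv\lambda(v'')\,z\pmod{W_i+W_j}$$
for every $v''\in V_l$. As $V_l$ is a plane, it contains a non-zero vector
on which $\lambda$ vanishes. For this vector, (G1) gives $\kappa=0$. Then
(G2) shows that $\lambda$ vanishes on all of $V_l$. So $\lambda=0$, and in
particular
$$c(\n,W)=0.$$

\smallskip
\noindent\emph{Step 5: The values in $U$.}
Equation \eqref{eq:cocycle} on $(x_i,y_i,u_i)$ reduces to
$$\gamma_{ii}(x_i)\,q_i-\gamma_{ii}(y_i)\,p_i=0,$$
so $\gamma_{ii}=0$. Together with $G_i=0$, \eqref{eq:after} and
\eqref{eq:cross u}, this shows that $c(V,U)\subseteq W$. Equation
\eqref{eq:cocycle} on $(x_i,y_i,u_j)$ then gives $c(u_i,u_j)=0$.

It remains to consider $c(v,v')$, whose $V$-component is now zero. The
right-hand side of \eqref{eq:three again} vanishes, and the three terms on
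the left lie in $W_l$, $W_i$ and $W_j$. By (G1), each of them is zero. So,
by (F2),
$$c(v,v')_U\in\C u_i+\C u_j.$$
The bracket $V_i\times V_i\to\C u_i$ is non-degenerate. Hence there are
linear maps $\varphi_{ij}\colon V_j\to V_i$, for $i\neq j$, such that
$[v,\varphi_{ij}v']$ is the component of $c(v,v')$ in $\C u_i$. Let
$\varphi\colon V\to V$ be their sum. By (F1),
$$\partial\varphi(v,v')\equiv[\varphi_{ji}v,v']+[v,\varphi_{ij}v']
\equiv c(v,v')\pmod W.$$
On $V_i\times V_i$ and on $V\times U$, the map $\partial\varphi$ takes
values in $W$. It vanishes on $U\times U$ and on $\n\times W$. Thus
$c-\partial\varphi$ takes values in $W$ and vanishes on $\n\times W$. Being
a cocycle, it lies in $Z^2(\q;W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:component}]
The centre of $\n$ is $W$, and $\n/W=\q$. By
Proposition~\ref{prop:cocycles}, we may apply
Proposition~\ref{prop:criterion} to $\n$. Hence $\CC_{k,m}$ is an
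irreducible component of $\LL_n$, and it contains a smooth point of the
Jacobi scheme. By Lemma~\ref{lem:q}, its dimension is
$$n^2+m(2k^2+k)-(2k^2+4k)-m(3k+m),$$
which is the stated number. A central extension of $\q$ has class at most
$3$. This is a closed condition, so it holds throughout $\CC_{k,m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degeneration}]
Let $\EE$ be the set of central extensions of $\q$ by $\C^m$. We first
observe that
\begin{equation}\label{eq:lower}
\dim\Der(\g)\geq2k(m+1)\qquad\text{for all }\g\in\EE.
\end{equation}
Indeed, write $\g=V\oplus U\oplus W$, with $W$ central and $\g/W=\q$. Then
$[\g,\g]\subseteq U\oplus W$, so $\Hom(V,W)$ consists of derivations of
$\g$. These induce zero on $\q$, whereas $\ad b$ induces a non-zero
derivation of $\q$ for each non-zero $b\in V$. This proves
\eqref{eq:lower}.

The function $\dim\Der$ is upper semicontinuous. By
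Propositions~\ref{prop:criterion}, \ref{prop:der} and~\ref{prop:cocycles},
the algebra $\n$ has an open neighbourhood $\mathcal O$ in $\LL_n$ that is
contained in $\EE$ and on which $\dim\Der\leq2k(m+1)$. Suppose that
$\n'\in\mathcal O$ is a degeneration of $\g$. Then the orbit of $\g$ meets
$\mathcal O$, so $\g\in\EE$. By \eqref{eq:lower},
$\dim\Der(\g)\geq\dim\Der(\n')$. By \eqref{eq:orbit}, the degeneration is
not proper.

This applies in particular to $\n$, which has class $3$ and which may be
taken with rational structure constants, by Lemma~\ref{lem:general}.
Finally, $m=6$ with $k\geq10$ gives $n=36,39,42,\dots$, while $m=7$ and
$m=8$ with $k\geq12$ give $n=43,46,\dots$ and $n=44,47,\dots$ respectively.
\end{proof}

\section{Consequences and Examples}\label{sec:consequences}

We first count the components that we have found.

\begin{corollary}
For $n\geq42$, the variety $\LL_n$ has at least $\lfloor(n-35)/12\rfloor$
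irreducible components that consist of nilpotent Lie algebras. One of its
nilpotent components has dimension $n^3/32+O(n^2)$.
\end{corollary}

\begin{proof}
If $m\equiv n$ modulo $3$ and $6\leq m\leq(n-15)/4$, then $k=(n-m)/3$
satisfies $k\geq m+5$, and Theorem~\ref{thm:component} applies. There are
at least $\lfloor(n-35)/12\rfloor$ such $m$. The centre of a member of
$\EE$ has dimension at least $m$, with equality for $\n$. By
semicontinuity, the general member of $\CC_{k,m}$ has centre of dimension
exactly $m$, so these components are distinct. For the largest admissible
$m$, both $k$ and $m$ are $n/4+O(1)$. The last assertion then follows from
the dimension formula.
\end{proof}

For comparison, Neretin \cite{Ner} showed that $\dim\LL_n$ is asymptotic to
$2n^3/27$. So a nilpotent component can have dimension of the same order as
the whole variety.

The next result explains why the deformations used in \cite{G-O,HG-T} do
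not lead out of the nilpotent locus in our examples.

\begin{corollary}
Every derivation of $\n$ is nilpotent, and so is every derivation of every
ideal of codimension one in $\n$.
\end{corollary}

\begin{proof}
The first statement follows from Proposition~\ref{prop:der}. For the
second, write $\n=\C x\oplus\h$ with $\h$ an ideal, and let
$D\in\Der(\h)$. Letting $x$ act on $\h$ by $\ad x+tD$, for $t\in\C$,
defines a line in $\LL_n$ through $\n$. Since $\CC_{k,m}$ is the only
component through $\n$, it contains this line. Hence $(\ad x+tD)^3=0$ on
$\h$ for all $t$. The coefficient of $t^3$ gives $D^3=0$.
\end{proof}

A real Lie algebra is a \emph{contraction} of another if it lies in the
closure of its $\GL_n(\mathbb R)$-orbit in the Euclidean topology.

\begin{corollary}
For $n=36$, $n=39$ and every $n\geq42$, there is a real nilpotent Lie
algebra of dimension $n$ that is not a contraction of any real Lie algebra
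not isomorphic to it.
\end{corollary}

\begin{proof}
Take $\n$ with rational structure constants, and let $\n_{\mathbb R}$ be
the real Lie algebra that they define. Suppose that $\n_{\mathbb R}$ is a
contraction of $\g$. Then $\n$ is a degeneration of $\g\otimes\C$, so
$\g\otimes\C\cong\n$ by the proof of Theorem~\ref{thm:degeneration}. The
real points of the complex orbit of $\n$ form a manifold. The real orbit of
$\n_{\mathbb R}$ has the same dimension as this manifold, and so is open in
it. It therefore meets the real orbit of $\g$, and $\g\cong\n_{\mathbb R}$.
\end{proof}

We finish by collecting the homology of the derivation complex in the three
degrees that we have met.

\begin{example}\label{ex:homology}
Take $\n$ with rational structure constants, and let $X$ be a corresponding
nilmanifold. Write $h_r=\dim_\Q H_r(\Der(\MM_X,\MM_X;1))$. Then
$$h_1=m,\qquad h_0=k(2m-1),\qquad h_{-1}=2(m-1)k^2-2k-m^2.$$
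The first number is the dimension of the centre. By the theorem of Lupton
and Smith, it is also the rank of $\pi_1(\map(X,X;1))$. The second follows
from Proposition~\ref{prop:der}, since the inner derivations have dimension
$3k$. The third is
$$\dim Z^2(\n;\n)-\dim B^2(\n;\n)=\dim\CC_{k,m}-\big(n^2-2k(m+1)\big).$$
Thus $h_{-1}$ is the codimension of the general orbit in $\CC_{k,m}$. It is
positive, so no member of $\CC_{k,m}$ is rigid. In the smallest case,
$(k,m)=(10,6)$,$$(h_1,h_0,h_{-1})=(6,110,944).$$
The component $\CC_{10,6}\subset\LL_{36}$ has dimension $2100$, and it
contains a $944$-parameter family of counterexamples to the
Grunewald--O'Halloran conjecture.
\end{example}

\begin{thebibliography}{99}

\bibitem{Bor} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Graduate
Texts in Math., vol.~126, Springer, 1991.

\bibitem{D-L} J.~Dixmier and W.~G.~Lister, \emph{Derivations of nilpotent
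Lie algebras}, Proc. Amer. Math. Soc. \textbf{8} (1957), 155--158.

\bibitem{G-O} F.~Grunewald and J.~O'Halloran, \emph{Deformations of Lie
algebras}, J. Algebra \textbf{162} (1993), 210--224.

\bibitem{HG-M-V} J.~F.~Herrera-Granada, O.~Marquez and S.~Vera,
\emph{Degenerations to filiform Lie algebras of dimension 9}, Comm. Algebra
\textbf{50} (2022).

\bibitem{HG-T2} J.~F.~Herrera-Granada and P.~Tirao, \emph{Filiform Lie
algebras of dimension 8 as degenerations}, J. Algebra Appl. \textbf{13}
(2014).

\bibitem{HG-T} J.~F.~Herrera-Granada and P.~Tirao, \emph{The
Grunewald--O'Halloran conjecture for nilpotent Lie algebras of rank
$\geq1$}, Comm. Algebra \textbf{44} (2016), 2180--2192.

\bibitem{I-E} A.~Iarrobino and J.~Emsalem, \emph{Some zero-dimensional
generic singularities; finite algebras having small tangent space},
Compositio Math. \textbf{36} (1978), 145--188.

\bibitem{I-K-V} N.~Ismailov, I.~Kaygorodov and Yu.~Volkov, \emph{The
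geometric classification of Leibniz algebras}, Internat. J. Math.
\textbf{29} (2018).

\bibitem{Jel} J.~Jelisiejew, \emph{Elementary components of Hilbert schemes
of points}, J. London Math. Soc. (2) \textbf{100} (2019), 249--272.

\bibitem{L-S} G.~Lupton and S.~B.~Smith, \emph{Rank of the fundamental
group of a component of a function space}, arXiv preprint, February 2005.

\bibitem{Ner} Yu.~A.~Neretin, \emph{An estimate of the number of parameters
defining an $n$-dimensional algebra}, Math. USSR-Izv. \textbf{30} (1988),
283--294.

\bibitem{N-R} A.~Nijenhuis and R.~W.~Richardson, \emph{Deformations of Lie
algebra structures}, J. Math. Mech. \textbf{17} (1967), 89--105.

\bibitem{Nom} K.~Nomizu, \emph{On the cohomology of compact homogeneous
spaces of nilpotent Lie groups}, Ann. of Math. (2) \textbf{59} (1954),
531--538.

\bibitem{Ver} M.~Vergne, \emph{Cohomologie des alg\`ebres de Lie
nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de
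Lie nilpotentes}, Bull. Soc. Math. France \textbf{98} (1970), 81--116.

\end{thebibliography}

\end{document}
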